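\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\inte}{int}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{cor}[lema]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lema]{Remark}

\title{Topological linearization of holomorphic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F75, 32S65; Secondary 37C15, 37F50, 34M35}
\keywords{holomorphic vector fields, complex flows, Hartman--Grobman theorem, Siegel domain, resonances, small divisors}

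\begin{document}

\begin{abstract}
When is the complex flow of a holomorphic vector field topologically conjugate, near a zero, to the flow of its linear part? Chaperon, proving a conjecture of Camacho, Kuiper and Palis, showed that it always is if no two eigenvalues are collinear over $\RR$. We answer the question for every invertible diagonalizable linear part. A germ is topologically linearizable if and only if, for each real line of eigenvalues, it is holomorphically linearizable on an invariant manifold tangent to the corresponding eigenspaces. Resonances and small divisors that involve several lines are never an obstruction.

The sufficiency comes from a splitting theorem that also allows Jordan blocks. In particular, every weakly hyperbolic germ is topologically conjugate to the product of its restrictions to the invariant manifolds of the rays of eigenvalues.
\end{abstract}

\maketitle

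\section*{Introduction}

Let $X$ be a germ of holomorphic vector field vanishing at $0\in\CC^n$, with invertible linear part $A$ and local complex flow $\varphi^X_t$. Two such germs $X,Y$ are \emph{topologically conjugate} if there is a germ of homeomorphism $h$ of $(\CC^n,0)$ with $h(\varphi^X_t(z))=\varphi^Y_t(h(z))$ for all small $t\in\CC$ and $z\in\CC^n$. We ask when $X$ is \emph{topologically linearizable}, that is, topologically conjugate to $A$.

Let $\Lambda$ be the semisimple part of $A$. An \emph{eigenline} is a real line $L\subset\CC$ through $0$ that contains an eigenvalue, and $E_L$ is the sum of the generalized eigenspaces of the eigenvalues in $L$. We say that $X$ is \emph{linear along $L$} if there is a holomorphic germ $\gamma:(E_L,0)\to(\CC^n,0)$, tangent to the inclusion, such that
\[
 D\gamma(w)\,\Lambda w=X(\gamma(w)).
\]
Our main result is the following criterion.

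\begin{mainthm}\label{thmA}
Suppose that $A$ is invertible and diagonalizable. Then $X$ is topologically linearizable if and only if it is linear along every eigenline.
\end{mainthm}

The Hartman--Grobman theorem does not apply to complex flows, since each eigenvalue is neutral for some direction of time. Its complex analogue was first studied under the generic assumption that the eigenvalues are pairwise independent over $\RR$. Guckenheimer \cite{G} treated the Poincar\'e domain, where $0$ is outside the convex hull of the spectrum. In the complementary Siegel domain, generic linear fields were classified by Camacho, Kuiper and Palis \cite{CKP}, Il'yashenko \cite{Il} and Ladis \cite{La}. It was conjectured in \cite{CKP} that the nonlinear terms do not affect the topology, and Chaperon \cite{Ch} proved this. His theorem is the case of Theorem~\ref{thmA} in which every $E_L$ has dimension one; the condition is then automatic.

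With collinear eigenvalues, obstructions appear already for $n=2$: resonant nodes \cite{CS} and non-linearizable saddles \cite{PY}. Theorem~\ref{thmA} identifies all the obstructions in every dimension. To our knowledge, no such criterion was previously known.

\medskip
The sufficiency follows from a more general statement. Let $R_1,\dots,R_m$ be the \emph{eigenrays}, the open half-lines from $0$ that contain eigenvalues. To each $R_j$ corresponds a holomorphic invariant manifold $W_j$, tangent to the generalized eigenspaces of the eigenvalues in $R_j$ (Lemma~\ref{lem:conv}). An eigenline is \emph{one-sided} or \emph{two-sided} according as it contains one or two eigenrays.

\begin{mainthm}[Splitting]\label{thmB}
Suppose that $A$ is invertible and that $X$ is linear along every two-sided eigenline. Then $X$ is topologically conjugate to the product
\[
 X|_{W_1}\times\dots\times X|_{W_m}.
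\]
\end{mainthm}

If there is no two-sided eigenline, $X$ is called \emph{weakly hyperbolic}, and the hypothesis is empty. For such germs Chaperon \cite{Ch} obtained finite determinacy up to $C^k$ conjugacy. Theorem~\ref{thmB} reduces their topological classification to the case of a single ray (Corollary~\ref{cor:weak}). The idea that only the restrictions to the rays should matter is due to Eckl and L\"onne \cite{EL}, who conjectured it for foliations in the Poincar\'e domain.

\medskip
For example, let the eigenvalues be $1,2,\omega,\omega^2$, with $\omega=e^{2\pi i/3}$, and let $\zeta_1,\dots,\zeta_4$ be eigencoordinates. There are infinitely many resonances, but exactly two topological conjugacy classes. They are distinguished by the vanishing of the coefficient of $\zeta_1^2\,\partial_{\zeta_2}$. Likewise
\[
 x(1+uv)\,\partial_x-y\,\partial_y+iu(1+xy)\,\partial_u-iv\,\partial_v
\]
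is topologically linearizable, though not formally so. It ceases to be topologically linearizable if $uv$ is replaced by $xy$. As for small divisors, Bruno's condition is needed only within each eigenline (Corollary~\ref{cor:bruno}).

\medskip
We prove Theorem~\ref{thmB} by Moser's path method \cite{Mo}. As in \cite{A,G,CKP}, we cut the leaves with a small sphere. Along the resulting curves the argument of $\langle X(z),z\rangle$ increases, except near the directions of the eigenrays. Thus the part of a leaf inside the sphere resembles a polygon with one side for each ray. We solve the infinitesimal conjugacy equation on each leaf by requiring its $j$th component to vanish at the midpoint of the $j$th side. The vector field obtained in this way is continuous, and we show that its trajectories are unique.

\medskip
Sections~\ref{sec:prelim} and~\ref{sec:coord} construct the invariant manifolds and the coordinates. Section~\ref{sec:leaves} describes the leaves, and Section~\ref{sec:linear} solves the equation on them. Theorems~\ref{thmB} and~\ref{thmA} are proved in Sections~\ref{sec:split} and~\ref{sec:crit}. The last section lists the cases that remain open.

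\section{Preliminaries}\label{sec:prelim}

We use coordinates $z=(\zeta_1,\dots,\zeta_n)$ in which $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$, and the Hermitian product $\langle\cdot,\cdot\rangle$ that they define, linear in its first argument. Write $R_j=\RR_{>0}e^{i\theta_j}$, and let $E_j$ be the sum of the eigenspaces of $\Lambda$ for the eigenvalues in $R_j$. A \emph{cone} is a closed convex cone $K\subset\CC$ with vertex $0$. \emph{Half-planes} are closed and have $0$ on their boundary. Put $E_K=\bigoplus_{R_j\subset K}E_j$. The components of a vector $z$ in $E_j$ and $E_K$ are denoted by $z_j$ and $z_K=\pi_K(z)$.

By the formal Poincar\'e--Dulac theorem \cite[Section~4]{IY}, there are a formal field $N$ commuting with $\Lambda$ and a formal map $\Gamma$ tangent to the identity with $D\Gamma\cdot N=X\circ\Gamma$. Put
\[
 W_K=\Gamma(E_K),\qquad W_j=\Gamma(E_j),\qquad r_L=\Gamma\circ\pi_L\circ\Gamma^{-1}.
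\]

\begin{lema}\label{lem:formal}
For a cone $K$, $W_K$ is the only formal invariant submanifold tangent to $E_K$. For a half-plane $H$ with boundary $L$, the restriction of $r_L$ is the only formal retraction $W_H\to W_L$ that carries $X$ to $X$.
\end{lema}

\begin{proof}
We may assume $X=N$. A monomial $\zeta^k\partial_{\zeta_l}$ of $N$ satisfies $k\cdot\lambda=\lambda_l$. If $\zeta^k$ involves only variables of $E_K$, then $\lambda_l\in K$. If it involves only variables of $E_H$ and $\lambda_l\in L$, then it involves only variables of $E_L$. This proves the invariance of $E_K$ and the equivariance of $\pi_L$ on $E_H$.

Write another invariant manifold as the graph of a map $u$ over $E_K$, or another retraction as $\pi_L+u$ with $u|_{E_L}=0$. The lowest homogeneous part of $u$ is killed by the operator $u\mapsto Du\cdot Az-Au$. On the space of maps concerned, the eigenvalues $k\cdot\lambda-\lambda_l$ of this operator are nonzero, by the first paragraph. Hence $u=0$.
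\end{proof}

\begin{lema}\label{lem:conv}
Each $W_j$ is convergent. Let $H$ be a half-plane with boundary $L$, and if $L$ is a two-sided eigenline assume that $X$ is linear along it. Then $W_H$, $W_L$ and $r_L|_{W_H}$ are convergent.
\end{lema}

\begin{proof}
Suppose first that $L$ is not a two-sided eigenline. After a slight rotation of $H$ we find $\tau$ such that $\Re\tau\lambda_k<0$ for $\lambda_k\in H$ and $\Re\tau\lambda_k>0$ otherwise. Then $W_H$ is the stable manifold of $\tau X$, which is holomorphic \cite[Section~7]{IY}. The spectrum of $X|_{W_H}$ is in the Poincar\'e domain, so this field is holomorphically conjugate to a normal form \cite[Section~5]{IY}. By Lemma~\ref{lem:formal}, $W_L$ and the retraction are linear in the normalizing coordinates, and so is $W_j$ for $R_j\subset H$. Every $R_j$ lies in such a half-plane.

Now let $L$ be two-sided. Choose coordinates in which $X=\Lambda$ on $E_L$, and write $H=\{\lambda:\Re\tau\lambda\le0\}$. Put $G=\tau(X-A)$ and $\pi=\pi_H-\pi_L$. For $w\in E_L$ and $\xi\in\operatorname{im}\pi$ consider the equation, for $\sigma\ge0$,
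\begin{multline*}
 u(\sigma)=e^{\sigma\tau A}\xi+\int_0^\sigma e^{(\sigma-r)\tau A}\pi\, G\bigl(e^{r\tau\Lambda}w+u(r)\bigr)\,dr\\
 -\int_\sigma^\infty e^{(\sigma-r)\tau A}(1-\pi)\,G\bigl(e^{r\tau\Lambda}w+u(r)\bigr)\,dr .
\end{multline*}
Here $G$ vanishes on $E_L$, $DG(0)=0$, and $|e^{r\tau\Lambda}w|=|w|$. Fix $b>0$ smaller than every nonzero $|\Re\tau\lambda_k|$. For small $(w,\xi)$ the right side is a contraction of a small ball for the norm $\sup e^{b\sigma}|u(\sigma)|$. Its fixed point depends holomorphically on $(w,\xi)$, and $e^{\sigma\tau\Lambda}w+u(\sigma)$ is a real orbit of $\tau X$.

The map $\Phi(w,\xi)=w+u(0)$ is tangent to the inclusion of $E_H$, and $\Phi(w,0)=w$. Uniqueness of the fixed point gives
$\varphi^X_{\sigma\tau}\Phi(w,\xi)=\Phi(e^{\sigma\tau\Lambda}w,\pi u(\sigma))$ for small $\sigma\ge0$. So the image of $\Phi$ is invariant and $\Phi(w,\xi)\mapsto w$ is an equivariant retraction. Lemma~\ref{lem:formal} identifies them with $W_H$ and $r_L$.
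\end{proof}

\section{Adapted coordinates}\label{sec:coord}

From here to the end of the proof of Theorem~\ref{thmB}, $X$ satisfies the hypothesis of that theorem.

\begin{prop}\label{prop:coord}
After a holomorphic change of coordinates tangent to the identity, $W_K=E_K$ for every cone $K$, and the fields
\[
 X^0(z)=\sum_jX(z_j),\qquad P=X-X^0
\]
have the following properties.
\begin{enumerate}
\item[(i)] If $H$ is a half-plane and $R_j\not\subset\inte H$, then $P_j=0$ on $E_H$.
\item[(ii)] If $L$ is a two-sided eigenline, then $X=X^0=\Lambda$ on $E_L$.
\end{enumerate}
\end{prop}

\begin{proof}
For each eigenline choose a holomorphic chart $\kappa_L:W_L\to E_L$ tangent to the identity, which linearizes $X|_{W_L}$ if $L$ is two-sided. The formal map $\widehat y=\sum_L\kappa_L\circ r_L$ is tangent to the identity.

Let $L$ be the line containing $R_j$, and let $H$ be a half-plane. If $\partial H=L$, then $\widehat y_j|_{W_H}$ converges by Lemma~\ref{lem:conv}. If $R_j\not\subset H$, then $\widehat y_j|_{W_H}=0$. Indeed, $r_L$ maps $W_H$ into $W_{H\cap L}$, and $\kappa_L$ maps $W_{H\cap L}$ to $E_{H\cap L}$ by Lemma~\ref{lem:formal}.

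Thus $\widehat y_j$ satisfies finitely many congruences $\widehat y_j\equiv g_H$ modulo the ideal of $W_H$, with $g_H$ convergent. These form a system of linear equations with convergent coefficients. By faithful flatness of the completion, the system has a convergent solution $y_j$ with the same $1$-jet as $\widehat y_j$.

Take $y=\sum y_j$ as new coordinates. Then $W_H=E_H$ for all $H$, and $W_K=E_K$ follows by taking intersections. On $E_H$ the retraction onto $E_{\partial H}$ becomes $\pi_{\partial H}$, so $X_j(z)=X_j(z_{\partial H})$ there whenever $R_j\subset\partial H$. This gives (i) and (ii).
\end{proof}

The field $X^0$ is the product in Theorem~\ref{thmB}. We join it to $X$ by
\[
 X^s=X^0+sP,\qquad 0\le s\le1 .
\]
Every $X^s$ has linear part $A$ and is tangent to every $E_K$.

A linear change commuting with $\Lambda$ makes $A-\Lambda$ small, and a homothety then makes the nonlinear terms small. Neither affects Proposition~\ref{prop:coord}. So we may assume that $X^s$ is holomorphic and $|X^s(z)-\Lambda z|\le\ep$ for $|z|<3$. By Cauchy's inequalities, $X^s-\Lambda$ and $P$ are $O(\ep)$ in $C^3$ norm for $|z|\le2$. \emph{The constants $C$, and those implicit in $O(\cdot)$, depend only on $\lambda_1,\dots,\lambda_n$; we take $\ep$ small in terms of them.}

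\medskip
We record the estimates that will be used. Suppose that $dz/d\sigma=\tau X^s(z)$, with $\sigma$ real and $|\tau|=1$. Since $E_H$ is invariant, the vector $u=z-z_H$ satisfies
\begin{equation}\label{eq:normal}
 \frac{du}{d\sigma}=\tau\Lambda u+O(\ep|u|).
\end{equation}
Let $R_j\subset L$. By (i), $P_j$ vanishes on $E_H$ for both half-planes $H$ bounded by $L$. These two subspaces span $\CC^n$, so $P_j$ and $DP_j$ vanish on $E_L$, and
\begin{equation}\label{eq:P}
 P_j=O(\ep|z-z_L|^2),\qquad DP_j=O(\ep|z-z_L|).
\end{equation}
Finally, put $c(z)=\langle X^s(z),z\rangle$. Then $d|z|^2/d\sigma=2\Re\tau c$, and
\begin{equation}\label{eq:c}
 c=\sum_k\lambda_k|\zeta_k|^2+\rho_1,\qquad
 \frac{dc}{d\sigma}=2\sum_k\lambda_k\Re(\tau\lambda_k)|\zeta_k|^2+\rho_2,
\end{equation}
with $\rho_1,\rho_2=O(\ep|z|^2)$. For a two-sided eigenline $L$ we have the better bound
\begin{equation}\label{eq:two}
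 \rho_1,\rho_2=O(\ep|z-z_L|^2).
\end{equation}
To see this, put $G=X^s-\Lambda$. Then $G_L=sP_L=O(\ep|z-z_L|^2)$ and $G-G_L=O(\ep|z-z_L|)$. This bounds $\rho_1=\langle G,z\rangle$, and also the derivative of $\sum\lambda_k|\zeta_k|^2$ along $\tau G$. The rest of $\rho_2$ is the derivative of $\rho_1$, which vanishes to second order on $E_L$, along a field tangent to $E_L$.

\section{Leaves and their boundary curves}\label{sec:leaves}

\subsection{Straight directions}
The eigenlines divide the circle of real lines through $0$ into open intervals. Choose an \emph{auxiliary line} in each interval. Let $\HH$ be the finite set of half-planes bounded by an auxiliary line or by a two-sided eigenline. Write $H=\{\lambda:\Re\tau_H\lambda\le0\}$ with $|\tau_H|=1$.

\begin{lema}\label{lem:straight}
Let $H\in\HH$, and consider the real flow of $\tau_HX^s$ in $|z|<2$.
\begin{enumerate}
\item[(a)] On $E_H$ one has $d|z|^2/d\sigma\le-C^{-1}|z-z_{\partial H}|^2$.
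\item[(b)] No forward orbit outside $E_H$ stays in the closed unit ball.
\item[(c)] If $\partial H$ is auxiliary, then $d^2|z|^2/d\sigma^2\ge C^{-1}|z|^2$.
\end{enumerate}
\end{lema}

\begin{proof}
Parts (a) and (c) follow from \eqref{eq:c} and \eqref{eq:two}. By \eqref{eq:normal}, $|z-z_H|$ grows exponentially, which gives (b).
\end{proof}

Let $K(z)$ be the cone generated by the rays $R_j$ with $z_j\ne0$. It is constant on the leaves of $X^s$. Each nonempty \emph{stratum} $S_K=\{z:K(z)=K\}$ is open in $E_K$.

\begin{lema}\label{lem:separate}
The cone $K(z)$ is determined by the set of $H\in\HH$ with $z\in E_H$.
\end{lema}

\begin{proof}
Let $R_j\not\subset K=K(z)$. It suffices to find $H\in\HH$ that contains $K$ but not $R_j$. If $K$ contains a line, this line is a two-sided eigenline, and one of the half-planes it bounds will do. Otherwise the cone $K'$ generated by $K$ and $-R_j$ contains no line. The lines meeting $K'$ only at $0$ form an open interval whose ends are eigenlines. One of them is therefore auxiliary, and we take the side of it that contains $K'$.
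\end{proof}

\subsection{The boundary of a leaf}
Fix $s$ and a point $z$ with $0<|z|<1$. Let $\LL$ be the universal cover of the leaf of $X^s$ through $z$ in the open ball of radius $2$, with a base point over $z$. Complex time is a locally injective holomorphic function $t$ on $\LL$, and the natural map $\phi:\LL\to\CC^n$ satisfies $d\phi/dt=X^s(\phi)$. We give $\LL$ the flat metric $|dt|$.

Let $\Omega$ be the component of $\{|\phi|<1\}$ containing the base point. Its closure $\overline\Omega$ is complete, because from the closed unit ball the flow is defined on a disc of times of fixed radius.

\begin{lema}\label{lem:transverse}
The function $c\circ\phi$ does not vanish on $\partial\Omega$.
\end{lema}

\begin{proof}
Suppose that $q\in\partial\Omega$, $p=\phi(q)$ and $c(p)=0$. We show that $q$ is a local minimum of $|\phi|^2$, which contradicts $q\in\overline\Omega$. If $p\in E_L$ with $L$ two-sided, then $|\phi|^2$ is a sum of exponentials of real affine functions of $t$. It is convex and has a critical point at $q$, so we are done.

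Otherwise, fix a unit direction $\tau$, and let $L$ be the line of a ray $R_j$ that minimizes $|\Re\tau e^{i\theta_j}|$. By \eqref{eq:c}, the second derivative of $|\phi|^2$ in this direction is
\[
 4\sum_k(\Re\tau\lambda_k)^2|\zeta_k|^2+2\Re\tau\rho_2\ \ge\ C^{-1}|p-p_L|^2-2|\rho_2| .
\]
If $L$ is two-sided, this is positive by \eqref{eq:two}. If $L$ is one-sided, $c(p)=0$ gives $|p_L|^2\le C(|p-p_L|^2+\ep)$. Then $|p-p_L|\ge C^{-1}$, and the derivative is again positive.
\end{proof}

So $\partial\Omega$ is a smooth curve. On each of its components write $c=|c|e^{i\theta}$, and use the arclength parameter $\sigma\in\RR$ given by
\[
 \frac{dt}{d\sigma}=\tau=-ie^{-i\theta}.
\]
A closed component is traversed periodically, and $\theta$ is taken as a continuous real function of $\sigma$. The rate of growth associated with an eigenvalue $\lambda\in R_j$ is
\begin{equation}\label{eq:rate}
 \Re\tau\lambda=\Im(e^{-i\theta}\lambda)=|\lambda|\sin(\theta_j-\theta).
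\end{equation}

Choose $0<\delta\le\pi/8$ such that any two of the angles $\theta_j,\theta_j+\pi$ either coincide or differ by at least $2\delta$, modulo $2\pi$. Put $\beta=\frac14\min|\lambda_k|\sin\delta$, and choose $0<\eta<\delta$ with $\eta\max|\lambda_k|\le\beta/2$.

A \emph{$j$-passage} is a maximal open interval of parameters on which $|\theta-\theta_j|<\eta$ modulo $2\pi$. For $\sigma$ in a passage, let $d(\sigma)\in(0,\infty]$ be its distance to the complement of that passage in $\RR$.

\begin{lema}\label{lem:passage}
\begin{enumerate}
\item[(a)] Outside the passages, $d\theta/d\sigma\ge C^{-1}$.
\item[(b)] Let $R_j\subset L$. On a $j$-passage, $|\phi-\phi_L|\le2e^{-2\beta d(\sigma)}$. If the passage is unbounded above, then $K(z)$ lies in the half-plane $\{\theta_j-\pi\le\arg\le\theta_j\}$. If it is unbounded below, then $K(z)$ lies in the opposite half-plane.
\end{enumerate}
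\end{lema}

\begin{proof}
Put $\mu_k=e^{-i\theta}\lambda_k$. By \eqref{eq:c} and \eqref{eq:rate},
\[
 |c|\,\frac{d\theta}{d\sigma}=2\sum_k(\Im\mu_k)^2|\zeta_k|^2+O(\ep).
\]
Outside the passages each $\mu_k$ makes an angle at least $\eta$ with the positive real axis. Hence $C(\Im\mu_k)^2\ge\Re\mu_k+\frac12\min|\lambda_l|$. Multiply by $|\zeta_k|^2$ and add. Since $\sum|\zeta_k|^2=1$ and $\sum\Re\mu_k\,|\zeta_k|^2=|c|+O(\ep)$, the sum in the display is at least $C^{-1}$. As $|c|\le C$, this proves (a).

For (b), let $H=\{\theta_j-\pi\le\arg\le\theta_j\}$ and $u=\phi-\phi_H$. On the passage, the rates \eqref{eq:rate} of the eigenvalues outside $H$ are at least $4\beta$. So $|u|$ grows at rate at least $2\beta$, by \eqref{eq:normal}. Since $|u|\le1$, we get $|u(\sigma)|\le e^{-2\beta(\sigma_+-\sigma)}$, where $\sigma_+\le\infty$ is the upper end of the passage. The opposite half-plane is treated in the same way, with $\sigma$ reversed.
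\end{proof}

By (a), $\theta$ takes each value outside the intervals $(\theta_j-\eta,\theta_j+\eta)+2\pi\mathbb Z$ at most once, and crosses it upward and transversally. In particular,
\begin{equation}\label{eq:monotone}
 \theta(\sigma')\le\theta(\sigma)+2\eta\qquad\text{for }\sigma'\le\sigma .
\end{equation}
Moreover, as $\sigma\to+\infty$, either $\theta\to+\infty$ or the curve ends in an unbounded passage. The analogous alternative holds as $\sigma\to-\infty$.

\begin{prop}[Shape of the leaves]\label{prop:shape}
Let $K=K(z)$.
\begin{enumerate}
\item[(i)] If $K=\CC$, then $\overline\Omega$ is a closed disc. Its boundary has exactly one $j$-passage per period, for every $j$.
\item[(ii)] Let $K=\{\theta_a\le\arg\le\theta_b\}$, with $0\le\theta_b-\theta_a\le\pi$. Then $\partial\Omega$ is connected. It begins with an unbounded $a$-passage and ends with an unbounded $b$-passage. For each $R_j\subset\inte K$ it has exactly one $j$-passage, which is bounded. For some $H\in\HH$ containing $K$, the flow in the direction $\tau_H$ identifies $\partial\Omega\times[0,\infty)$ with $\overline\Omega$.
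\end{enumerate}
\end{prop}

\begin{proof}
(i) Fix $H\in\HH$ with auxiliary boundary. By Lemma~\ref{lem:straight}(b), $\partial\Omega$ is not empty. It has no unbounded passage, by Lemma~\ref{lem:passage}(b), so $\theta\to\pm\infty$ as $\sigma\to\pm\infty$. Hence there is a bounded maximal interval $J$ on which $\Re\tau_Hc<0$.

From each point of $J$ the orbit of direction $\tau_H$ enters $\Omega$. By Lemma~\ref{lem:straight}(b) and (c), it returns to $\partial\Omega$ transversally. The return time is continuous, and by (c) it tends to $0$ at the ends of $J$. The union of these open segments is open in $\Omega$. Its closure is compact and is obtained by adding points of $\partial\Omega$. So this union is $\Omega$, and $\overline\Omega$ is compact.

The surface $\LL$ is simply connected and noncompact, so a component of $\partial\Omega$ bounds a disc. By the maximum principle $|\phi|<1$ inside it, and the disc is $\Omega$. By the Gauss--Bonnet formula its tangent $-ie^{-i\theta}$ turns exactly once. Thus $\theta$ increases by $2\pi$ in each period.

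(ii) If $K$ is a half-plane, take $H=K$. Otherwise take $H\supset K$ with auxiliary boundary, as in Lemma~\ref{lem:separate}. The leaf lies in $E_H\setminus E_{\partial H}$. By Lemma~\ref{lem:straight}(a), $|\phi|$ has negative derivative in the direction $\tau_H$. By part (b) of that lemma, applied to $-H$, every backward orbit reaches the unit sphere. This gives the product structure, and shows that $\partial\Omega$ is connected.

We can take $\theta_a-\eta<\theta<\theta_b+\eta$ along $\partial\Omega$. If $K=H$, this follows from $\Re\tau_Hc<0$. Otherwise it follows from \eqref{eq:c}, since $\sum\lambda_k|\zeta_k|^2$ lies in $K$ and has modulus at least $C^{-1}$. So the curve ends in a $j$-passage with $\theta_a\le\theta_j\le\theta_b$, and Lemma~\ref{lem:passage}(b) forces $j=b$. In the same way it begins with an $a$-passage. In between, it crosses the interval around each intermediate $\theta_j$ exactly once.
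\end{proof}

The only other possibility for $z\ne0$ is that $K(z)$ is a two-sided eigenline. We shall not need the shape of $\Omega$ in that case.

\section{The conjugacy equation along a leaf}\label{sec:linear}

For $\nu\in\{0,1\}$ consider the equation
\begin{equation}\label{eq:var}
 \frac{dV}{dt}=DX^s(\phi)\,V+\nu P(\phi).
\end{equation}
Its solutions are holomorphic on the simply connected surface $\LL$. We call a solution \emph{centred} if it is bounded on $\overline\Omega$ and, for every $j$,
\begin{itemize}
\item $V_j$ vanishes at the midpoint of each bounded $j$-passage;
\item on each unbounded $j$-passage, $|V_j|$ is bounded by a multiple of $e^{-2\beta d(\sigma)}$.
\end{itemize}
If the passage is all of $\RR$, the second condition means that $V_j=0$ on it.

\begin{prop}\label{prop:estimate}
A centred solution satisfies $|V|\le C\ep\nu$ on $\overline\Omega$, and $|V_j|\le C\ep\nu\,e^{-2\beta d(\sigma)}$ on every $j$-passage.
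\end{prop}

\begin{proof}
Put $M=\sup_{\overline\Omega}|V|$ and $Q=\ep(M+\nu)$. Fix $j$, and let $R_j\subset L$. The component $X^0_j$ depends only on $z_j$, so \eqref{eq:P} gives
\begin{equation}\label{eq:Vj}
 \frac{dV_j}{dt}=\bigl(\Lambda+O(\ep)\bigr)V_j+g_j,\qquad |g_j|\le CQ\,|\phi-\phi_L|\le CQ .
\end{equation}
We shall use the following consequence of Gronwall's inequality. Suppose that a unit-speed path in $\overline\Omega$ ends at $q$, and that its direction $\tau$ satisfies $\Re\tau\lambda\le-C^{-1}$ for all eigenvalues $\lambda\in R_j$. If the path starts at $q_0$, then $|V_j(q)|\le|V_j(q_0)|+CQ$. If it has infinite length, then $|V_j(q)|\le CQ$, because $V$ is bounded.

\smallskip\noindent
(i) \emph{Points of a $j$-passage.} We may assume that the passage is not $\RR$. By \eqref{eq:rate} and the choice of $\eta$, the homogeneous part of \eqref{eq:Vj} grows at rate at most $\beta$ in either direction along the passage. Starting at $\sigma$, move in the direction in which $d$ increases, up to a point $\sigma_0$. By Lemma~\ref{lem:passage}(b),
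\[
 |V_j(\sigma)|\le e^{\beta|\sigma-\sigma_0|}|V_j(\sigma_0)|+CQ\int_0^\infty e^{\beta r}e^{-2\beta(d(\sigma)+r)}\,dr .
\]
Take for $\sigma_0$ the midpoint if the passage is bounded, and let $|\sigma_0|\to\infty$ otherwise. The first term disappears, so $|V_j(\sigma)|\le CQe^{-2\beta d(\sigma)}$.

\smallskip\noindent
(ii) \emph{Boundary points with $|\theta-\theta_j|\le\pi/2$ modulo $2\pi$.} Suppose that $\theta_j+\eta\le\theta\le\theta_j+\pi/2$ at the given point. Follow $\partial\Omega$ backward as long as $\theta\ge\theta_j+\eta$. By \eqref{eq:monotone}, $\sin(\theta_j-\theta)\le-\sin\eta$ on this arc. The arc is infinite or starts at the end of a $j$-passage, so $|V_j|\le CQ$ at the given point. The case $\theta_j-\pi/2\le\theta\le\theta_j-\eta$ is the same with $\sigma$ reversed.

\smallskip\noindent
(iii) \emph{Arbitrary points.} From $q\in\overline\Omega$ follow the direction $e^{-i\theta_j}$ as far as possible in $\overline\Omega$. Either this path is infinite, or it stops at a boundary point where $\Re(e^{-i\theta_j}c)\ge0$, to which (ii) applies. On the reversed path $\Re\tau\lambda=-|\lambda|$ for $\lambda\in R_j$. Hence $|V_j(q)|\le CQ$.

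\smallskip
Summing over $j$ gives $M\le C\ep(M+\nu)$. For small $\ep$ it follows that $M\le C\ep\nu$ and $Q\le C\ep\nu$.
\end{proof}

\begin{prop}\label{prop:field}
For $\nu=1$, equation \eqref{eq:var} has exactly one centred solution $V$. Let $v(z,s)$ be its value at the base point, and put $v(0,s)=0$. Then, for $|z|<1$ and $0\le s\le1$:
\begin{enumerate}
\item[(a)] $|v|\le C\ep$, and $v(\phi,s)=V$ on $\Omega$;
\item[(b)] $v$ is smooth in $(z,s)$ when $z$ is restricted to a stratum;
\item[(c)] $v$ is continuous.
\end{enumerate}
\end{prop}

\begin{proof}
Uniqueness is Proposition~\ref{prop:estimate} with $\nu=0$. Given existence, (a) follows from the same proposition and from the fact that being centred does not depend on the base point in $\Omega$.

\smallskip\noindent
\emph{Existence and (b).} Let $K=K(z)$. If $K$ is a line, then $P=0$ on $E_K$, and $V=0$ is centred. Otherwise put $F=\bigoplus_{R_j\subset\inte K}E_j$. If $R_j\not\subset\inte K$, some half-plane $H\supset K$ has $R_j\not\subset\inte H$, so $P_j=0$ on $E_K$ by Proposition~\ref{prop:coord}. Hence, at the points of $E_K$, $P$ takes values in $F$ and $DX^s$ preserves $F$. For either value of $\nu$, the $F$-valued solutions of \eqref{eq:var} therefore form an affine space of dimension $\dim F$.

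These solutions are bounded on $\overline\Omega$. This is clear in case (i) of Proposition~\ref{prop:shape}. In case (ii), \eqref{eq:rate} shows that $F$ is uniformly contracted as one moves toward either end of $\partial\Omega$ within the unbounded passages. So $V$ is bounded on $\partial\Omega$. The space $F$ is also uniformly contracted in the direction $\tau_H$, so $V$ is bounded on $\overline\Omega$.

Thus an $F$-valued solution is centred exactly when, for each $R_j\subset\inte K$, the component $V_j$ vanishes at the midpoint of the unique $j$-passage. This is a square linear system for the initial value of $V$. The homogeneous system has only the zero solution, so the system is solvable.

The midpoints are reached by following a path from the base point that meets $\partial\Omega$ transversally, and then a bounded arc of $\partial\Omega$. The ends of the passages are transversal crossings of $\theta$. Hence the coefficients of the system depend smoothly on $(z,s)$ for $z\in S_K$, and (b) follows.

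\smallskip\noindent
\emph{Continuity.} Let $(z^{(i)},s_i)\to(z,s)$. Since $v$ is bounded, it suffices to show that if $v(z^{(i)},s_i)$ has a limit $v_\infty$, then $v_\infty=v(z,s)$. We may assume $z^{(i)}\ne0$. Write $\Omega^{(i)}$ and $V^{(i)}$ for the corresponding domains and centred solutions.

Suppose that $z\ne0$, and let $V^\infty$ be the solution of \eqref{eq:var} on $\LL$ with initial value $v_\infty$. A compact path in $\Omega$ from the base point determines a path of complex times. For large $i$ the same times give a path in $\Omega^{(i)}$, along which $V^{(i)}\to V^\infty$. So $V^\infty$ is bounded on $\overline\Omega$.

A path that ends transversally on $\partial\Omega$ can be slightly shortened or prolonged so as to end on $\partial\Omega^{(i)}$. The boundary curves through these endpoints converge on compact intervals of $\sigma$, together with the solutions on them. Indeed, they are integral curves of $-i(\bar c/|c|)X^s$, which is smooth in $(z,s)$ where $c\ne0$. By transversality, the finite ends of the passages converge. So on each passage of $\partial\Omega$ the functions $d$ converge pointwise in $(0,\infty]$, and the midpoints of bounded passages converge. The vanishing at midpoints and the second estimate of Proposition~\ref{prop:estimate} therefore pass to the limit. Thus $V^\infty$ is centred, and $v_\infty=v(z,s)$.

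If $z=0$, the flow from $z^{(i)}$ stays in the unit ball on discs of times whose radii tend to infinity. In the limit, $e^{tA}v_\infty$ is bounded on $\CC$. It is then constant, and $v_\infty=0$ since $A$ is invertible.
\end{proof}

\section{The splitting theorem}\label{sec:split}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Take $\ep$ so small that $|v|\le1/8$, and consider the equation
\begin{equation}\label{eq:path}
 \frac{dz}{ds}=v(z,s).
\end{equation}
By Peano's theorem, every initial condition $(z,s_0)$ with $|z|<1/4$ lies on a solution defined on $[0,1]$. All such solutions stay in $|z|<3/8$.

Let $z(s)$ be one of them, let $\varphi^s$ be the flow of $X^s$, and let $t\in\CC$. Suppose that the segment $\varphi^s_{rt}(z(s))$, $0\le r\le1$, lies in the open unit ball for all $s$ in some interval. We claim that on that interval
\begin{equation}\label{eq:equiv}
 s\longmapsto\varphi^s_t(z(s))\quad\text{is also a solution of \eqref{eq:path}.}
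\end{equation}
Indeed, as a function of $t$, the derivative $\frac{d}{ds}\varphi^s_t(z(s))$ satisfies \eqref{eq:var} with $\nu=1$ and has initial value $v(z(s),s)$. So it is the centred solution, and Proposition~\ref{prop:field}(a) applies. If $z(s)=0$, the derivative is zero and the claim is clear.

Next we show that $z(s)$ stays in one stratum. Let $H\in\HH$, and suppose that $z(s_1)\in E_H$ for some $s_1$. Fix $T>0$ and consider the segments $\varphi^s_{r\tau_H}(z(s))$, $0\le r\le T$. For $s=s_1$ the segment lies in $|z|<3/8$, by Lemma~\ref{lem:straight}(a). As $s$ moves away from $s_1$, and while the segment remains in the unit ball, its points move with speed at most $1/8$, by \eqref{eq:equiv}. So it lies in $|z|\le1/2$ for all $s\in[0,1]$. Since $T$ is arbitrary, Lemma~\ref{lem:straight}(b) gives $z(s)\in E_H$ for all $s$. By Lemma~\ref{lem:separate}, $K(z(s))$ is constant.

Two solutions with the same initial condition thus lie in the same stratum, on which $v$ is locally Lipschitz. Hence they coincide. For a continuous equation, uniqueness implies continuous dependence on the initial condition. The map $h:z(0)\mapsto z(1)$ is therefore a germ of homeomorphism fixing $0$; its inverse is obtained by solving \eqref{eq:path} backward. By \eqref{eq:equiv}, $h\circ\varphi^0_t=\varphi^1_t\circ h$ for small $t$.
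\end{proof}

\begin{cor}\label{cor:weak}
Two weakly hyperbolic germs are topologically conjugate if and only if they have the same eigenrays and their restrictions to the manifolds of each ray are topologically conjugate. If no ray contains a resonance among its own eigenvalues, a weakly hyperbolic germ is topologically linearizable, whether or not $A$ is diagonalizable.
\end{cor}

\begin{proof}
The sufficiency is Theorem~\ref{thmB}. Conversely, a conjugacy matches the stable manifolds in every direction of time that is hyperbolic for both germs. Given a ray, choose two such directions whose half-planes meet in a thin sector around it. The two stable manifolds intersect in the manifold of that ray if it is an eigenray, and in $\{0\}$ otherwise. This proves the necessity. In the last assertion, each $X|_{W_j}$ is holomorphically linearizable by Poincar\'e's theorem.
\end{proof}

\section{The criterion and its arithmetic consequences}\label{sec:crit}

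\begin{proof}[Proof of Theorem~\ref{thmA}]
If $X$ is linear along every eigenline, then each $X|_{W_j}$ is holomorphically linearizable, and Theorem~\ref{thmB} applies.

Conversely, suppose that $h\circ e^{t\Lambda}=\varphi^X_t\circ h$ near $0$. Let $L=\{\lambda:\Re\tau\lambda=0\}$ be an eigenline, with $|\tau|=1$, and put $\psi_\sigma=\varphi^X_{\sigma\tau}$. A small open ball $D\subset E_L$ around $0$ is invariant under $e^{\sigma\tau\Lambda}$, so $W=h(D)$ is invariant under $\psi_\sigma$ for all real $\sigma$.

The flow $\psi$ has a $C^1$ local centre manifold tangent to $E_L$, which contains every orbit that stays close to $0$ for all real times \cite{Va}. It therefore contains $W$, and $W$ is open in it by invariance of domain. Thus $W$ is an invariant $C^1$ manifold tangent to $E_L$.

We show that $W$ is complex. Choose $b>0$ with $|\Re\tau\lambda_k|\ge4b$ for $\lambda_k\notin L$. Shrink $D$ so that on $W$ we have $\|DX-\Lambda\|\le b/2$, and all tangent vectors satisfy $|u-u_L|\le|u_L|$. For $p\in W$ put
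\[
 U_p=\bigl\{u\in\CC^n:\ \sup_{\sigma\in\RR}e^{-b|\sigma|}\,|D\psi_\sigma(p)u|<\infty\bigr\}.
\]
This is a complex vector space. The orbit $u(\sigma)=D\psi_\sigma(p)u$ of a tangent vector stays tangent to $W$, so $|u_L|$ varies at rate at most $b$ along it. Hence $T_pW\subset U_p$.

On the other hand, $\pi_L$ is injective on $U_p$. To see this, write a nonzero vector in $\ker\pi_L$ as $u_++u_-$, according to the sign of $\Re\tau\lambda_k$. Suppose that $|u_+|\ge|u_-|$. The cone $|u_+|\ge|u-u_+|$ is forward invariant for the variational equation, and in it $|u_+|$ grows at rate at least $2b$. So $u\notin U_p$. If $|u_-|\ge|u_+|$, reverse time. Comparing dimensions gives $T_pW=U_p$. A $C^1$ manifold with complex tangent spaces is a complex manifold.

We finish with the classical averaging argument. The holomorphic maps
\[
 \kappa_T=\frac1T\int_0^Te^{-\sigma\tau\Lambda}\circ\pi_L\circ\psi_\sigma\,d\sigma:\ W\longrightarrow E_L
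\]
are uniformly bounded, fix $0$, and are tangent to the identity. By Montel's theorem they converge along some sequence $T\to\infty$ to a map $\kappa$. It satisfies $\kappa\circ\psi_\sigma=e^{\sigma\tau\Lambda}\circ\kappa$, and $\gamma=\kappa^{-1}$ shows that $X$ is linear along $L$.
\end{proof}

For an eigenline $L$, let $\omega_L(p)$ be the minimum of $|k\cdot\lambda-\lambda_l|$ over the eigenvalues $\lambda_l\in L$ and the monomials $\zeta^k$ on $E_L$ with $2\le|k|\le p$. \emph{Bruno's condition on $L$} \cite{Br} asks that $\omega_L$ never vanish and that $\sum_{r\ge1}2^{-r}\log\bigl(1/\omega_L(2^r)\bigr)<\infty$. For a pair of eigenvalues with ratio $-\alpha<0$, it says that $\alpha$ is a Bruno number; in particular $\alpha$ is irrational.

\begin{cor}\label{cor:bruno}
Let $A$ be invertible and diagonalizable.
\begin{enumerate}
\item If Bruno's condition holds on every eigenline, then every germ with linear part $A$ is topologically linearizable.
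\item Suppose that $\dim E_L\le2$ for all $L$. Then every germ with linear part $A$ is topologically linearizable if and only if no ratio $\lambda_k/\lambda_l$ is an integer $\ge2$ and every negative ratio is minus a Bruno number.
\end{enumerate}
\end{cor}

\begin{proof}
We use P\"oschel's theorem \cite{Po}. Let a germ of biholomorphism $f$ have linear part $\operatorname{diag}(\mu_1,\dots,\mu_n)$, and let $E$ be a coordinate subspace. Suppose that the divisors $|\mu^k-\mu_l|$, for monomials $\zeta^k$ on $E$ with $|k|\ge2$ and for all $l$, satisfy Bruno's condition. Then there is a holomorphic germ $\gamma:E\to\CC^n$, tangent to the inclusion, with $f\circ\gamma=\gamma\circ Df(0)$.

Apply this to $E=E_L$ and $f=\varphi^X_t$, where $tL=\RR$ and $t$ is chosen so that $e^{t\lambda_l}\notin\RR$ for $\lambda_l\notin L$. The divisors are at least a constant times $\min(1,|k\cdot\lambda-\lambda_l|)$ if $\lambda_l\in L$, and are bounded below otherwise. So $\gamma$ exists. It is unique, since no divisor vanishes. For every $r\in\CC$ the map $\varphi^X_r\circ\gamma\circ e^{-r\Lambda}$ has the same properties, and hence equals $\gamma$. Thus $X$ is linear along $L$, and (1) follows from Theorem~\ref{thmA}.

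The sufficiency in (2) is a case of (1). If the condition fails on $L$, there is a germ on $E_L\cong\CC^2$ with linear part $A|_{E_L}$ that is not holomorphically linearizable. For a rational ratio, add a resonant monomial. For an irrational ratio, Yoccoz \cite{Y} provides a non-linearizable germ of $(\CC,0)$ with the corresponding multiplier, and P\'erez-Marco and Yoccoz \cite{PY} realize it as the holonomy of a saddle with that ratio. Take the product with the linear field on the other coordinates. By Lemma~\ref{lem:formal} it is not linear along $L$, and Theorem~\ref{thmA} applies.
\end{proof}

\begin{remark}[Foliations]\label{rem:fol}
Let $A$ be invertible and diagonalizable. Suppose that for each eigenline there is a holomorphic function $u_L$, with $u_L(0)=1$, such that $u_LX$ is linear along $L$, by a map $\gamma_L$. In the coordinates given by $w\mapsto\sum_L\gamma_L(w_L)$, put $u=\prod_Lu_L(\gamma_L(w_L))$. Then $uX$ is linear along all the eigenlines. By Theorem~\ref{thmA}, the foliation of $X$ is topologically equivalent to that of $A$.
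\end{remark}

\section{Further questions}\label{sec:questions}

Our results leave the following problems open.

\begin{enumerate}
\item Theorem~\ref{thmB} allows Jordan blocks only on one-sided eigenlines. What replaces Theorem~\ref{thmA} when a two-sided eigenline carries a Jordan block? Most real orbits in $E_L$ in the neutral direction are then unbounded, and both halves of the proof break down.
\item Is the condition of Remark~\ref{rem:fol} also necessary for the topological linearization of the foliation? Our proof of necessity uses that $h$ preserves time.
\item If $X$ is not linear along a two-sided eigenline but all the $W_L$ converge, is $X$ topologically conjugate to the product of the fields $X|_{W_L}$?
\end{enumerate}

\subsection*{AI declaration}
The arguments and the text of this paper were produced by Claude (Anthropic).

\end{document}
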